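\documentclass{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\sH}{\mathsf H}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Large randomly interleaved linear codes satisfy the replica symmetric formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine the conditional entropy of binary linear codes that are glued along uniform random permutations and transmitted over binary memoryless symmetric channels. Up to an error $O(n^{-1/60})$ per coordinate, it is the largest value of the replica symmetric trial entropy over the fixed points of density evolution. The codes being glued are arbitrary: no sparsity, convergence or convexity is assumed. The result covers turbo codes as well as irregular, multi-edge and generalized low-density parity-check codes. For the erasure channel, it gives the dimension of the intersection of two randomly permuted codes.
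\end{abstract}

\section{Introduction}

Free probability describes sums of large matrices whose eigenbases are in generic position. Au, C\'ebron, Dahlqvist, Gabriel and Male \cite{ACDGM} showed that much of this description survives when the only randomness is a relabelling of the coordinates. Their idea has two parts.
\begin{enumerate}
\item Independent permutation invariant matrices of bounded norm interact, in the limit, as if their pieces were glued along a tree, whatever their internal structure. They are free over the diagonal.
\item Each matrix therefore acts on the others as a diagonal matrix, which is found by solving the subordination equation of \cite{BMS}.
\end{enumerate}
Coding theory has a parallel picture, which is largely conjectural.
\begin{enumerate}
\item Turbo codes and low-density parity-check (LDPC) codes are built by gluing the coordinates of fixed linear codes along random permutations, called interleavers.
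\item Each code is expected to act on the others as a memoryless channel, which is a fixed point of \emph{density evolution}. The \emph{replica symmetric formula} predicts that the entropy of the codeword given the channel output is the largest \emph{trial entropy} of such a fixed point.
\end{enumerate}
For Gaussian vectors the two pictures agree: observing the coordinates in independent noise adds a diagonal matrix to the precision matrix, and the posterior variances form the diagonal of a resolvent. Here we pose the question of \cite{ACDGM} for codes, and we prove the replica symmetric formula for all binary linear codes and all binary memoryless symmetric channels.

\subsection{Background}

We begin with the usual description of symmetric channels \cite[Chapter 4]{RU}. Logarithms are natural.

\begin{Def}
\begin{itemize}
\item A \emph{channel} is a probability measure $c$ on $[0,1]$. On input $x\in\F_2$, it draws a \emph{reliability} $\tau$ of law $c$ and outputs $\tau$ and $x+\xi$, where $\mathbb P(\xi=1\mid\tau)=(1-\tau)/2$. Up to equivalence, every binary memoryless symmetric channel has this form. The channel $\delta_1$ is perfect, $\delta_0$ erases its input, and their mixtures are the erasure channels. The set of channels is denoted by $\cP$.
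\item The \emph{magnetization} of a random bit $B$ given some data is $M=\E[(-1)^B\mid\text{data}]$. A bit of magnetization $M$ has entropy $\log2-\eta(M)$, where
$$\eta(z)=\sum_{k\geq1}\gamma_kz^{2k},\qquad \gamma_k=\frac1{2k(2k-1)}.$$
\item For signed measures on $[0,1]$ we set $c[k]=\int z^{2k}\,dc(z)$ and $(a,c)=\sum_{k\geq 1}\gamma_k\,a[k]\,c[k]$. The associated norm $\|\cdot\|$ induces the weak topology on $\cP$, for which $\cP$ is compact.
\item The channel $a\circledast c$ sends the same bit through $a$ and through $c$ independently. The channel $a\boxtimes c$ is the law of the product of independent reliabilities of laws $a$ and $c$. We write $\sH(c)$ for the entropy of a uniform bit given its output through $c$. One has
$$\sH(c)=(\delta_1-c,\delta_1),\qquad \sH(a\circledast c)=(\delta_1-a,\delta_1-c).$$
\end{itemize}
\end{Def}

The replica analysis of turbo codes goes back to \cite{Mon00}. For LDPC codes, Montanari \cite{Mon05} proved by interpolation that the trial entropy is a lower bound, under a convexity condition on the check degrees, and conjectured that the bound is tight; see also \cite{KuM}. The formula underlies the Maxwell construction of \cite{MMU,MMRU}, which predicts the threshold of optimal decoding.

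Tightness is known in several cases. Giurgiu, Macris and Urbanke \cite{GMU} obtained it for a class of LDPC ensembles by spatial coupling. The works \cite{CKPZ,CHLMPP} treat low-density generator matrix codes and other factor graphs that satisfy a positivity condition. The rate of LDPC codes with given degrees was found in \cite{CEGHR}. These proofs concern sparse graphs, and they rely on a convexity property that gives the interpolation error a sign. Convexity in the channel fails in general \cite{KM}. For the sparse stochastic block model, where the same obstacle appears, Dominguez and Mourrat obtained a one-sided bound \cite{DM1} and represented the limit, if it exists, by an unspecified critical point \cite{DM2}. To our knowledge, the formula was open on general symmetric channels for turbo codes, multi-edge ensembles and generalized LDPC codes.

\subsection{Subordination for two codes}

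Let $C$ be a linear subspace of $\F_2^N$, and send a uniform word of $C$ through the channel $c$, coordinate by coordinate. Let $h_C(c)$ be the entropy of the word given the output, divided by $N$. Let $e_C(c)\in\cP$ be the law of the absolute magnetization of a uniformly chosen coordinate, given the outputs of the \emph{other} coordinates. Here is the simplest case of Theorem \ref{Main}.

\begin{Th}\label{First}
Let $C_1,C_2\subset\F_2^N$ be linear codes, $\omega$ a channel and $\sigma$ a uniform permutation of the coordinates. Given $\sigma$, let $X$ be uniform on $C_1\cap\sigma C_2$ and let $Y$ be its output through $\omega$. Then
$$\frac1N H(X\mid Y,\sigma)=\max_{a,b}\big\{h_{C_1}(\omega\circledast b)+h_{C_2}(a)-\sH(a\circledast b)\big\}+O(N^{-1/60}),$$
where the maximum runs over the solutions in $\cP^2$ of
$$a=\omega\circledast e_{C_1}(\omega\circledast b),\qquad b=e_{C_2}(a).$$
The implied constant is absolute.
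\end{Th}

As in \cite{ACDGM}, the two objects need not converge in any sense, and the answer is expressed through quantities attached to each of them separately at size $N$. Unlike the subordination equation, the system above may have many solutions. Selecting the right one is the main difficulty.

\subsection{Method}

We first show that a code and $m$ copies of it, interleaved together, have almost the same entropy per coordinate, uniformly in $m$. As $m\to\infty$ the copies are glued along a tree, so this step is the counterpart of freeness over the diagonal. We then solve the model with many copies.

Several tools are borrowed. Revealing a few random coordinates to remove correlations is due to \cite{Mon08}. Concentration of the law of the magnetizations after a perturbation was proved in \cite{BP}, and we give a quantitative version. Interpolation between system sizes is used in \cite{BGT}. Our upper bound follows the scheme of \cite{ASS}, as applied in \cite{CKPZ}. The monotonicity of the trial entropy along density evolution comes from \cite{KYMP}. Comparison at a contact point is taken from the Hamilton--Jacobi approach to inference \cite{CMX,DM1}.

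Three observations replace convexity. The interpolation between two identical copies is flat by symmetry. Averaging over the number of revealed coordinates gives the interpolation error a sign, by Chebyshev's sum inequality. Finally, the best fixed point persists under perturbations in every direction.

Section \ref{Results} contains the statements, Section \ref{Examples} applies them to the standard ensembles, and Section \ref{Proofs} gives the proofs.

\section{Statements of results}\label{Results}

\subsection{The entropy of an interleaved code}

Fix $L\geq1$ and let $J=\{\pm1,\dots,\pm L\}$.

\begin{Def}
A \emph{constituent} of length $n$ consists of a linear code $C\subset\F_2^n$, channels $\omega_1,\dots,\omega_n$, and disjoint nonempty sets $P_j\subset[n]$, $j\in J$, with $|P_j|=|P_{-j}|=N_j$. The elements of $P=\bigcup_jP_j$ are its \emph{ports}. Given independent uniform bijections $\sigma_\ell:P_\ell\to P_{-\ell}$, $1\leq\ell\leq L$, the \emph{interleaved code} is
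$$C_\sigma=\{x\in C:\ x_i=x_{\sigma_\ell(i)}\text{ for all }\ell\text{ and }i\in P_\ell\}.$$
We denote by $nH_\sigma$ the entropy of a uniform word of $C_\sigma$, given the outputs of its coordinates through $\omega_1,\dots,\omega_n$.
\end{Def}

Several codes are glued by taking for $C$ their direct sum. A coordinate that is not transmitted has $\omega_i=\delta_0$.

A \emph{field} is a tuple $c\in\cP^J$. We write $\delta_0$ and $\delta_1$ for the constant fields, and for tuples of signed measures we set
$$c'_j=c_{-j},\qquad \rho_j=N_j/n,\qquad \la a,c\ra=\sum_{j\in J}\rho_j\,(a_j,c_j).$$
Note that $\la a,c'\ra=\la c,a'\ra$.

Let $X$ be uniform on $C$ and let $Y$ be its output through the $\omega_i$. Let $Y^c$ be obtained by sending each port of $P_j$ once more through $c_j$, and set $\Psi(c)=\frac1nH(X\mid Y,Y^c)$. For $i$ uniform in $P_j$, let $\cE_j(c)$ be the law of the absolute magnetization of $X_i$ given $Y$ and $(Y^c_u)_{u\neq i}$. The \emph{fixed points of density evolution} are the fields $a$ such that $a=\cE(a')$. They form a nonempty compact set (Section \ref{DE}). The \emph{trial entropy} is
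$$\cB(a)=\Psi(a')-\sum_{\ell=1}^L\rho_\ell\,\sH(a_\ell\circledast a_{-\ell}).$$

\begin{Th}\label{Main}
There is a constant $K_L$, depending only on $L$, such that every constituent satisfies
$$\Big|\,\E H_\sigma-\max_{a=\cE(a')}\cB(a)\Big|\leq K_L\,n^{-1/60}.$$
Moreover, $\mathbb P(|H_\sigma-\E H_\sigma|\geq x)\leq2e^{-nx^2/2}$ for all $x>0$.
\end{Th}

We have not tried to optimize the exponent.

\subsection{Variants}

When the constituents converge, the formula passes to the limit. This needs an argument, since a fixed point of the limit need not be a limit of fixed points.

\begin{Prop}\label{Limit}
Consider constituents of lengths tending to infinity, with $L$ fixed. Assume that each $\rho_j$ has a positive limit, and that $\Psi$ and $\cE$ converge uniformly on $\cP^J$ to $\Psi_\infty$ and $\cE_\infty$. Then $H_\sigma$ converges in probability to the maximum of the limiting trial entropy over the solutions of $a=\cE_\infty(a')$.
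\end{Prop}

For erasure channels, the problem is finite dimensional.

\begin{Prop}\label{Erasure}
If every $\omega_i$ is an erasure channel, the maximum in Theorem \ref{Main} is attained at a fixed point whose components are erasure channels.
\end{Prop}

\section{Examples}\label{Examples}

\subsection{Low-density parity-check codes}

Consider the configuration model with $N$ variable nodes and $E$ edges, with $\Lambda_d$ variable nodes of degree $d$ and $\Gamma_d$ check nodes of degree $d\geq1$. A variable node of degree $d$ is a repetition code with $d$ ports in $P_1$ and one further coordinate, which is transmitted through $\omega$. A check node of degree $d$ is a single parity-check code with $d$ ports in $P_{-1}$. Thus $n=N+2E$. By Theorem \ref{Main}, the expected conditional entropy of the codeword is, up to $O(n^{59/60})$, the maximum of
$$\sum_d\Lambda_d\,\sH(\omega\circledast y^{\circledast d})+\sum_d\Gamma_d\big[d\,\sH(x)-\sH(x^{\boxtimes d})\big]-E\,\sH(x\circledast y)$$
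over the solutions of
$$x=\sum_d\frac{d\Lambda_d}E\,\omega\circledast y^{\circledast(d-1)},\qquad y=\sum_d\frac{d\Gamma_d}E\,x^{\boxtimes(d-1)}.$$
No condition on the degrees is needed. For fixed degree proportions, the entropy per bit tends to zero exactly when no fixed point has positive trial entropy. This identifies the threshold of optimal decoding, defined through the conditional entropy.

\subsection{Other ensembles}

\begin{enumerate}
\item \emph{Turbo codes.} Given linear encoders $E_1,E_2$ on $\F_2^N$, take $C=\{(u,E_1u,v,E_2v)\}$. Let $P_1$ and $P_{-1}$ be the coordinates of $u$ and $v$, and transmit everything except $v$. The map $\cE$ is then the transfer map of the two constituent decoders. Serial concatenation is obtained by using the output of the first encoder as $P_1$.
\item \emph{Multi-edge and protograph codes.} Use one interleaver for each edge type.
\item \emph{Generalized LDPC codes.} Replace the parity checks by any linear codes. Their lengths may grow with $n$.
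\end{enumerate}

\subsection{Ranks of randomly permuted matrices}

Let $A$ be a matrix over $\F_2$ with $N$ columns. Keep each column independently with probability $x$, and let $Nf_A(x)$ be the expected dimension of the kernel of the resulting matrix. Then $f_A'(x)$ is the probability that a uniform column lies in the span of the other kept columns. Apply Theorem \ref{Main} and Proposition \ref{Erasure} with all $\omega_i=\delta_0$. For any two such matrices $A,B$ and a uniform permutation matrix $S$, we get
$$\frac1N\,\E\dim\ker\begin{pmatrix}A\\BS\end{pmatrix}=\max_{\substack{y=f_A'(x)\\x=f_B'(y)}}\big\{f_A(x)+f_B(y)-xy\big\}+O(N^{-1/60}).$$
The matrices may be dense.

\section{Proof of the theorems}\label{Proofs}

\subsection{Measurements and density evolution}\label{DE}

From now on $X$ is uniform on the code before interleaving, and $Y$ is its output. A \emph{measurement} sends a bit $X_u$ or $X_u+X_v$ through a channel. An \emph{edge} is a perfect measurement of $X_u+X_v$. The \emph{design} records which bits are measured and all reliabilities. It may be random, it is independent of $X$, and we always condition on it.

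For a list of $r$ measurements with output bits $Z$, set
$$\cF=r\log2-H(Z\mid Y,\text{design}).$$
By the chain rule, one more measurement of reliability $\tau$ increases $\cF$ by
\begin{equation}\label{incr}
\E\,\eta(\tau M),
\end{equation}
where $M$ is the magnetization of the measured bit given the previous data. In particular, each measurement contributes between $0$ and $\log2$, for every value of the design.

Let $\cF(C)$ be the value of $\cF$ for the edges $\{i,\sigma_\ell(i)\}$, and let $n\psi(c)$ be its value for the measurements $Y^c$. Given the outputs of these edges, $X$ is uniform on a coset of $C_\sigma$. Since the channels are symmetric, all cosets have the same conditional entropy. Hence
$$\E H_\sigma=\Psi(\delta_0)+\tfrac1n\cF(C)-\tfrac12\la\delta_1,\delta_1\ra,\qquad \Psi(c)=\Psi(\delta_0)+\psi(c)-\la c,\delta_1\ra.$$
As $\cB(a)=\Psi(a')-\frac12\la\delta_1-a,\delta_1-a'\ra$, it follows that
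\begin{equation}\label{reduce}
\E H_\sigma-\cB(a)=\tfrac1n\cF(C)-\psi(a')+\tfrac12\la a,a'\ra.
\end{equation}

For positive measures of equal mass, write $c\preceq\hat c$ if $\int\varphi\,dc\leq\int\varphi\,d\hat c$ for all continuous, convex and nondecreasing $\varphi$ on $[0,1]$. This relation is closed, and it implies $c[k]\leq\hat c[k]$ for all $k$. Every channel lies between $\delta_0$ and $\delta_1$. Tuples are compared componentwise.

\begin{Lem}\label{basic}
The maps $\psi$ and $\cE$ are continuous, $\cE$ preserves the order, and
\begin{equation}\label{grad}
\psi(\hat c)-\psi(c)=\int_0^1\big\la\cE\big((1-s)c+s\hat c\big),\hat c-c\big\ra\,ds.
\end{equation}
\end{Lem}

\begin{proof}
Fix a port $i$ and a function $\varphi$ as above. For a law $p$ on $\F_2^{P\setminus\{i\}}$, let $\xi$ have law $p$ and be independent of $(X,Y)$. Set
\begin{equation}\label{Phi}
\Phi_{i,\varphi}(p)=\E\,\varphi\Big(\big|\E[(-1)^{X_i}\mid Y,(X_u+\xi_u)_{u\in P\setminus\{i\}}]\big|\Big).
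\end{equation}
Conditionally on $Y$, this is a finite sum of terms $Q\varphi(|R|/Q)$, where $Q,R$ are linear in $p$ and $|R|\leq Q$. So $\Phi_{i,\varphi}$ is continuous and convex. It is also invariant under translations of $p$.

If $p$ is the product law with magnetizations $\tau_u$, then $\Phi_{i,\varphi}(p)$ is therefore convex and even in each $\tau_u$, hence nondecreasing on $[0,1]$. Integrating over the $\tau_u$ shows that $\cE$ is continuous and preserves the order.

By \eqref{incr}, $n\psi$ is affine in the channel $c_j$ used at a single port $i$. Its linear part is $(a,c_j)$, where $a$ is the law of the absolute magnetization of $X_i$ given the other data. Summing over the ports gives \eqref{grad}, and the continuity of $\psi$ follows.
\end{proof}

If $\hat c\succeq c$ or $\hat c\preceq c$, the moments of $\cE((1-s)c+s\hat c)-\cE(c)$ and those of $\hat c-c$ all have the same sign. In both cases, \eqref{grad} gives
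\begin{equation}\label{tangent}
\psi(\hat c)-\psi(c)\geq\la\cE(c),\hat c-c\ra.
\end{equation}

Let $t\in[0,1]$ and let $\mu=(\mu_j)_{j\in J}$ be positive measures of mass $1-t$. Define
$$\Fix(t,\mu)=\{a\in\cP^J:a=\cE(\mu+ta')\},\qquad G(t,\mu,a)=\psi(\mu+ta')-\tfrac t2\la a,a'\ra,$$
$$g(t,\mu)=\max_{a\in\Fix(t,\mu)}G(t,\mu,a).$$
A monotone sequence of fields converges, because its moments do. Iterating $a\mapsto\cE(\mu+ta')$ from $\delta_0$ thus shows that $\Fix(t,\mu)$ is nonempty. The set of triples $(t,\mu,a)$ with $a\in\Fix(t,\mu)$ is compact, so $g$ is upper semicontinuous. By \eqref{reduce}, our task is to compare $\cF(C)/n$ with $g(1,0)$.

\begin{Lem}\label{monotone}
Let $a\in\Fix(t,\mu)$ and $\hat\mu\succeq\mu$. There is $\hat a\in\Fix(t,\hat\mu)$ such that $\hat a\succeq a$ and
$$G(t,\hat\mu,\hat a)\geq G(t,\mu,a)+\la a,\hat\mu-\mu\ra.$$
The same statement holds with $\preceq$ in place of $\succeq$.
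\end{Lem}

\begin{proof}
By \eqref{tangent}, $G(t,\hat\mu,a)\geq G(t,\mu,a)+\la a,\hat\mu-\mu\ra$. Set $a^0=a$ and $a^{r+1}=\cE(\hat\mu+t(a^r)')$. This sequence is monotone, and it converges to some $\hat a\in\Fix(t,\hat\mu)$. With $d=a^{r+1}-a^r$, inequality \eqref{tangent} gives
$$G(t,\hat\mu,a^{r+1})-G(t,\hat\mu,a^r)\geq t\la a^{r+1},d'\ra-t\la a^r,d'\ra-\tfrac t2\la d,d'\ra=\tfrac t2\la d,d'\ra.$$
This is nonnegative, since all the moments of $d$ have the same sign.
\end{proof}

The next lemma removes the restriction to ordered perturbations.

\begin{Lem}\label{persist}
For $t>0$ and any $\mu$, there is a field $a$ such that, for every field $b$,
$$\liminf_{\eps\downarrow0}\frac{g(t-\eps,\mu+\eps b)-g(t,\mu)}\eps\geq\la a,b\ra-\tfrac12\la a,a'\ra.$$
\end{Lem}

\begin{proof}
Among the maximizers that define $g(t,\mu)$, choose $a$ with $\la a,\delta_1\ra$ largest. Then $a\in\Fix(t-\eps,\mu+\eps a')$, with value $g(t,\mu)+\frac\eps2\la a,a'\ra$. Since $\delta_1\succeq a'$, Lemma \ref{monotone} provides $a^\eps\succeq a$ in $\Fix(t-\eps,\mu+\eps\delta_1)$ with
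\begin{equation}\label{up}
G(t-\eps,\mu+\eps\delta_1,a^\eps)\geq g(t,\mu)+\eps\la a,\delta_1\ra-\tfrac\eps2\la a,a'\ra.
\end{equation}
Since $b\preceq\delta_1$, a second application gives
$$g(t-\eps,\mu+\eps b)\geq g(t,\mu)+\eps\Big(\la a,b\ra-\tfrac12\la a,a'\ra+\la a^\eps-a,b-\delta_1\ra\Big).$$
It remains to see that $a^\eps\to a$. Any limit point $\hat a$ lies in $\Fix(t,\mu)$, satisfies $\hat a\succeq a$, and is a maximizer by \eqref{up}. Hence $\la\hat a-a,\delta_1\ra\leq0$. This is a sum, with positive weights, of the nonnegative moments of $\hat a-a$. So $\hat a=a$.
\end{proof}

\subsection{Preliminary lemmas}

In this subsection, implied constants depend only on $L$. Given a bound $\nu$ on the length of the code, set
$$w=\lceil\nu^{3/5}\rceil,\qquad T=\lceil\nu^{4/5}\rceil,\qquad q=3T.$$
All the random designs that we use have the following form.

\begin{Def}
A \emph{scheme} consists of a code with channels, of length at most $\nu$, and of the following data.
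\begin{itemize}
\item There are at most $4L$ disjoint \emph{classes} of at least $q$ coordinates each. Class $j$ is listed in a uniform order $u_j(1),u_j(2),\dots$, independently of the other classes. The pairs $(j,s)$ are called \emph{positions}.
\item Some positions are grouped into disjoint \emph{slots}. Each slot has a random state, independent of the other states and of the orders. The state prescribes at most two measurements, with their reliabilities, which involve only the coordinates occupying that slot.
\item The positions $(j,s)$ with $s\leq q$ belong to no slot.
\end{itemize}
At \emph{level} $\theta<q$, we also measure perfectly the coordinates $u_j(s)$ for all $j$ and all $s\leq\theta$. A position $(j,s)$ is \emph{free} if $s>\theta$ and it belongs to no slot.
\end{Def}

Let $\cF^\theta$ be the value of $\cF$ at level $\theta$, and let $M^\theta(u)$ be the magnetization of $X_u$. Let $\hat\alpha^\theta_j$ be the empirical law of $|M^\theta(u)|$ over the coordinates in free positions of class $j$, and set $\alpha^\theta_j=\E\hat\alpha^\theta_j$. Averages over $\theta$ are always taken over $\{0,\dots,T-1\}$.

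We use the following \emph{exchangeability}. Given everything else, the coordinates in free positions are arranged uniformly, independently in each class, and the function $M^\theta$ does not depend on this arrangement.

\begin{Lem}\label{variance}
Let $\iota=-\log\mathbb P(X\mid Y,Z,\mathrm{design})$, evaluated at the true word $X$. Then $\operatorname{Var}\iota=O(\nu)$ at every level of every scheme. This remains true if the coordinates in some fixed free positions are also measured through a channel $c$.
\end{Lem}

\begin{proof}
We regard each of the single-coordinate measurements outside the slots as forming a slot of its own. Index by $o$ all channel uses, including those of $Y$, and let $B_o$ be the linear form that is sent. Then
$$\iota=\log\sum_{x}\prod_o\frac{\mathbb P(\xi_o+B_o(x)\mid\tau_o)}{\mathbb P(\xi_o\mid\tau_o)},$$
where $x$ runs over the code. So $\iota$ depends only on the design and the noise.

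Deleting the channel use $o$, with output bit $Z_o$, changes $\iota$ by
$$\log\mathbb P(Z_o\mid X,\text{design})-\log\mathbb P(Z_o\mid\text{other outputs},\text{design}).$$
Given the design, each term has second moment at most $2$, because $p\log^2p\leq1$ on $[0,1]$.

Write each uniform order as a product $(1\,r_1)(2\,r_2)\cdots$ of transpositions, where the $r_s$ are independent and $r_s$ is uniform among the indices at least $s$. Changing one $r_s$ affects at most three positions. Thus $\iota$ is a function of at most $3\nu$ independent variables: the $r_s$, the reliability and noise of each coordinate of $Y$, and the state and noise of each slot.

When one of these variables is resampled, the old and new systems coincide after deleting at most six channel uses from each. The choice of these depends only on the two designs. So the resampled value $\iota^{(s)}$ satisfies $\E(\iota-\iota^{(s)})^2=O(1)$. We conclude by the Efron--Stein inequality $\operatorname{Var}\iota\leq\frac12\sum_s\E(\iota-\iota^{(s)})^2$ \cite{BLM}.
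\end{proof}

For a set $B$ of coordinates, write $\chi_B=\prod_{u\in B}(-1)^{X_u}$. Since $\eta'=\operatorname{artanh}$ has norm less than $2$ in $L^2([-1,1])$, we have
\begin{equation}\label{holder}
|\eta(y)-\eta(z)|\leq2|y-z|^{1/2}.
\end{equation}

\begin{Lem}\label{decouple}
For every scheme there are numbers $e(\theta)\geq0$, of average $O(\nu^{-1/60})$, with the following properties. Fix at most $w$ free positions in each class, and let $A$ be the set of coordinates occupying them.
\begin{enumerate}
\item Let $B\subset A$ correspond to a fixed subset of these positions. Let $\cG$ be generated by the data at level $\theta$ and by a function of $X_{A\setminus B}$ and of independent randomness. Then
$$\Big\|\E[\chi_B\mid\cG]-\prod_{u\in B}M^\theta(u)\Big\|_{L^2}\leq|B|\,e(\theta)^2.$$
\item For every class $j$, one has $\E\|\hat\alpha^\theta_j-\alpha^\theta_j\|^2\leq e(\theta)$.
\end{enumerate}
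\end{Lem}

\begin{proof}
The function $D(\theta)=\sum_j\E M^\theta(u_j(q))^2$ is nondecreasing, with values in $[0,4L]$. Hence $\eps(\theta)=D(\theta+w)-D(\theta)$ has average at most $4Lw/T=O(\nu^{-1/5})$. We take
$$e(\theta)=K\big(\nu^{-1/30}+\eps(\theta)^{1/12}\big),$$
with $K$ large. Its average is $O(\nu^{-1/60})$ by Jensen's inequality, and $\eps(\theta)^{1/2}\leq e(\theta)^2$.

\emph{First assertion.} Suppose that $B=\{u\}$. By exchangeability, we may assume that $u=u_j(q)$ and that the rest of $A$ lies in positions of index $\theta+1,\dots,\theta+w$. Then $\cG$ is contained in the $\sigma$-field generated by the data at level $\theta+w$ and by independent randomness. By orthogonality of martingale increments,
\begin{equation}\label{stable}
\big\|\E[\chi_u\mid\cG]-M^\theta(u)\big\|_{L^2}\leq\eps(\theta)^{1/2}.
\end{equation}
For general $B$, pick $u\in B$ and write
$$\E[\chi_B\mid\cG]=\E\big[\chi_{B\setminus\{u\}}\,\E[\chi_u\mid\cG,X_{B\setminus\{u\}}]\bigm|\cG\big].$$
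Replace the inner expectation by $M^\theta(u)$, using \eqref{stable}, and proceed by induction on $|B|$.

\emph{Second assertion.} Fix a channel $c$ and set $\varphi(z)=\int\eta(\tau z)\,dc(\tau)$. Measure $u_j(\theta+1),\dots,u_j(\theta+w)$ successively through $c$. Let $\iota_s$ be the variable of Lemma \ref{variance} after $s$ of these measurements, and let $M_s$ be the magnetization of $u_j(\theta+s)$ just before it is measured. Then
$$\iota_{s-1}-\iota_s=\log\mathbb P(\xi_s\mid\tau_s)-\log\mathbb P(Z_s\mid\text{earlier data},\tau_s).$$
The terms $\log\mathbb P(\xi_s\mid\tau_s)$ are independent and identically distributed, with bounded variance. The term $-\log\mathbb P(Z_s\mid\text{earlier data},\tau_s)$ has bounded second moment, and its mean given the earlier data is $\log2-\varphi(M_s)$. Therefore
$$\iota_0-\iota_w+\sum_{s=1}^w\varphi(M_s)$$
differs from a constant by $O(\sqrt w)$ in $L^2$. By Lemma \ref{variance}, $\frac1w\sum_s\varphi(M_s)$ has standard deviation $O(\sqrt\nu/w)=O(\nu^{-1/10})$.

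By \eqref{holder} and \eqref{stable}, replacing each $M_s$ by $M^\theta(u_j(\theta+s))$ changes this average by at most $2\eps(\theta)^{1/4}$ in $L^2$. The new average is the mean of a sample without replacement, so it is within $w^{-1/2}$ of $(\hat\alpha_j^\theta,c)$ in $L^2$. With $d=\hat\alpha^\theta_j-\alpha^\theta_j$, we have shown that
$$\|(d,c)\|_{L^2}\leq\beta\quad\text{for all }c\in\cP,\qquad\text{where }\beta=O\big(\nu^{-1/10}+\eps(\theta)^{1/4}\big).$$

An independent copy $\tilde d$ of $d$ is a difference of two channels, so $\E(d,\tilde d)^2\leq4\beta^2$. Set $x_k=\gamma_k\E\,d[k]^2\leq\gamma_k$. Then
$$\sum_kx_k^2\leq\sum_{k,l}\gamma_k\gamma_l\big(\E\,d[k]d[l]\big)^2=\E(d,\tilde d)^2\leq4\beta^2.$$
H\"older's inequality now gives
$$\E\|d\|^2=\sum_kx_k\leq\sum_kx_k^{1/3}\gamma_k^{2/3}\leq\Big(\sum_kx_k^2\Big)^{1/6}\Big(\sum_k\gamma_k^{4/5}\Big)^{5/6}=O(\beta^{1/3}).\qedhere$$
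\end{proof}

\begin{Lem}\label{increments}
Let $A$ be as in Lemma \ref{decouple}, and let $u,v\in A$ occupy fixed positions in distinct classes $j,j'$. Suppose that some measurements involving only $A\setminus\{u,v\}$ have been added at level $\theta$. Then measuring $X_u$ through $c$ increases $\cF$ by $(\alpha^\theta_j,c)+O(e(\theta))$, and adding the edge $\{u,v\}$ increases $\cF$ by $(\alpha^\theta_j,\alpha^\theta_{j'})+O(e(\theta))$. The first statement also allows the added measurements to involve $v$.
\end{Lem}

\begin{proof}
By \eqref{incr}, \eqref{holder} and the first part of Lemma \ref{decouple}, the two increments equal $\E\int\eta(\tau M^\theta(u))\,dc(\tau)$ and $\E\,\eta(M^\theta(u)M^\theta(v))$, up to $O(e(\theta))$. By exchangeability, these are $(\alpha^\theta_j,c)$ and $\E(\hat\alpha^\theta_j,\hat\alpha^\theta_{j'})$. The last quantity differs from $(\alpha^\theta_j,\alpha^\theta_{j'})$ by $\E(\hat\alpha^\theta_j-\alpha^\theta_j,\hat\alpha^\theta_{j'}-\alpha^\theta_{j'})$, whose modulus is at most $e(\theta)$.
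\end{proof}

\subsection{Comparison with a tree of copies}

Let $C^{\oplus m}$ be the constituent made of $m$ copies of $C$, whose $j$-th set of ports is the union of the $m$ copies of $P_j$.

\begin{Prop}\label{doubling}
One has $|\cF(C^{\oplus2})-2\cF(C)|=O(n^{59/60})$, with a constant depending only on $L$.
\end{Prop}

\begin{proof}
Take $\nu=2n$. We delete the interleavers with $N_\ell\leq q$, which costs $O(q)$. We use the classes $(j,1)$ and $(j,2)$, the two copies of $P_j$. For $s\leq N_\ell$, the $s$-th slot of type $\ell$ consists of the $s$-th positions of the four classes $(\pm\ell,1)$ and $(\pm\ell,2)$. It carries two edges. In the \emph{parallel} state, these join $(\ell,1)$ to $(-\ell,1)$ and $(\ell,2)$ to $(-\ell,2)$. In the \emph{crossed} state, they join $(\ell,1)$ to $(-\ell,2)$ and $(\ell,2)$ to $(-\ell,1)$.

If all slots are parallel, $\cF$ equals $2\cF(C)$. A uniform interleaver of $C^{\oplus2}$, conditioned on sending $k$ ports of the first copy to the second copy, has the law given by $k$ crossed slots. So it suffices to show that any two deterministic choices of states give values of $\cF$ within $O(n^{59/60})$ of each other.

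Remove the first $q$ slots of each type, and replace $\cF$ by the average of $\cF^\theta$. This costs $O(q)$ and produces a scheme. Now change the state of one slot, of type $\ell$. Apply Lemma \ref{increments} to the scheme in which this slot is removed. Up to $O(e(\theta))$, the two states contribute
$$(\alpha^\theta_{\ell,1},\alpha^\theta_{-\ell,1})+(\alpha^\theta_{\ell,2},\alpha^\theta_{-\ell,2})\qquad\text{and}\qquad(\alpha^\theta_{\ell,1},\alpha^\theta_{-\ell,2})+(\alpha^\theta_{\ell,2},\alpha^\theta_{-\ell,1}).$$
The law of this scheme is invariant under exchanging the two copies. Hence $\alpha^\theta_{j,1}=\alpha^\theta_{j,2}$ for all $j$, and the two expressions are equal. Each change of state thus costs $O(n^{-1/60})$, and at most $n$ changes are needed.
\end{proof}

In the next two subsections the constituent is fixed, and constants may depend on it.

\subsection{The upper bound for many copies}

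\begin{Prop}\label{upper}
One has $\limsup_{R\to\infty}\cF(C^{\oplus R})/(Rn)\leq g(1,0)$.
\end{Prop}

\begin{proof}
Take $\nu=Rn$, and let $m$ range over $\nu^{9/10}\leq m<R$. We write $o(1)$ for a quantity whose modulus, averaged over $\theta$, tends to zero uniformly in $m$. Note that $q/m\to0$.

Let $\cS_m$ be the scheme on $C^{\oplus m}$ whose classes are the sets of ports, and whose slots carry the edges $\{u_\ell(s),u_{-\ell}(s)\}$ for $q<s\leq mN_\ell$. Let $\cS_m^-$ be obtained by removing the last $N_\ell$ slots of each type $\ell$. Let $a=(\alpha_j^\theta)_{j\in J}$ be the field of $\cS_m^-$ at level $\theta$. By Lemma \ref{increments},
\begin{equation}\label{edges}
\cF^\theta(\cS_m)-\cF^\theta(\cS_m^-)=\tfrac n2\la a,a'\ra+o(1).
\end{equation}

\emph{The law of the freed coordinates.} Assign to the ports $i\in P_j$ of $C$ the $N_j$ freed positions of class $-j$, and let $v(i)$ be the coordinate in the position assigned to $i$. Let $p$ be the conditional law of $(X_{v(i)})_{i\in P}$ given the data of $\cS_m^-$. Let $p_{a'}$ be the random product law whose magnetizations are independent, the one of index $i\in P_j$ having law $a_{-j}$. We claim that every fixed continuous and translation invariant function $\Phi$ satisfies
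\begin{equation}\label{cavity}
\E\Phi(p)=\E\Phi(p_{a'})+o(1).
\end{equation}
Indeed, by the first part of Lemma \ref{decouple}, the Fourier coefficients of $p$ are within $o(1)$ in $L^2$ of those of the product law with magnetizations $M^\theta(v(i))$. On product laws, $\Phi$ is a continuous function of the squared magnetizations, so it is a uniform limit of polynomials in them. Each class has at least $2T$ free positions. By exchangeability and the second part of Lemma \ref{decouple}, for fixed exponents $k_i$,
$$\E\prod_{i\in P}M^\theta(v(i))^{2k_i}=\prod_{j\in J}\prod_{i\in P_j}a_{-j}[k_i]+o(1).$$
This proves \eqref{cavity}. The same proof applies if one index $i$ is omitted and the data are enlarged by an edge joining $v(i)$ to a free coordinate that is not one of the $v(i')$.

\emph{Adding a copy.} Add to $\cS_m^-$ an independent copy $(X^\circ,Y^\circ)$ of the constituent, with an edge from each of its ports $i$ to $v(i)$. Call the result $\cS_m^+$. The new edges increase $\cF$ by $\E\Phi(p)$, where
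$$\Phi(p)=|P|\log2-H(X^\circ_P+\xi\mid Y^\circ),\qquad\xi\text{ independent of law }p.$$
Since $\E\Phi(p_{a'})=n\psi(a')$, we get $\cF^\theta(\cS_m^+)-\cF^\theta(\cS_m^-)=n\psi(a')+o(1)$.

Up to the numbering of the slots, $\cS_m^+$ has the law of $\cS_{m+1}$ conditioned on the event $\Omega$ that the ports of the last copy lie in slots, no two in the same one. This event has probability $1-O(q/m)$. When it fails, draw the positions of these ports afresh from their law given $\Omega$, and move them there by at most $|P|$ transpositions, chosen as a function of the old and new positions. The other ports remain uniformly ordered. This couples the two designs so that they agree on $\Omega$ and always differ by $O(1)$ measurements. Hence $\cF^\theta(\cS_{m+1})=\cF^\theta(\cS_m^+)+o(1)$. With \eqref{edges}, we obtain
\begin{equation}\label{step}
\cF^\theta(\cS_{m+1})-\cF^\theta(\cS_m)=n\,G(1,0,a)+o(1).
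\end{equation}

\emph{The field $a$ is almost a fixed point.} Fix $j$ and $k$, and let $u=u_j(q)$ in $\cS_{m+1}$. We compute $\E M^\theta(u)^{2k}$ in two ways.

First condition on $\Omega$. Then $u$ is a free coordinate of $\cS_m^-$, and the new data are a function of $(X_{v(i)})_{i\in P}$ and of independent randomness. By Lemma \ref{decouple}, the moment equals $a_j[k]+o(1)$.

Next, by symmetry between the copies, we may condition on $u$ belonging to the last copy. Then $u$ is uniform in $P_j$, and with probability $1-O(q/m)$ the other ports of that copy lie in distinct slots. On this event, the system has the following law. Start from $\cS_m^-$, attach the new copy by the edges $\{i,v(i)\}$ for $i\neq u$, and add one edge from $v(u)$ to the coordinate in position $(j,q)$ of $\cS_m^-$. Apply \eqref{cavity}, with the index $u$ omitted, to the function \eqref{Phi} with $\varphi(z)=z^{2k}$. The moment equals $\cE_j(a')[k]+o(1)$.

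Since $\sum_k\gamma_k<\infty$, it follows that $\sum_j\|a_j-\cE_j(a')\|=o(1)$. By compactness, for every $\delta>0$ there is $K_\delta$ such that every field $b$ satisfies
\begin{equation}\label{compact}
G(1,0,b)\leq g(1,0)+\delta+K_\delta\sum_j\|b_j-\cE_j(b')\|.
\end{equation}
Average \eqref{step} over $\theta$, use \eqref{compact} and sum over $m$. The initial term is $O(\nu^{9/10})$, and $\cF^\theta(\cS_R)=\cF(C^{\oplus R})+O(q)$. The limit superior is therefore at most $g(1,0)+\delta$.
\end{proof}

\subsection{The lower bound for many copies}

\begin{Prop}\label{lower}
One has $\liminf_{m\to\infty}\cF(C^{\oplus m})/(mn)\geq g(1,0)$.
\end{Prop}

\begin{proof}
Take $\nu=mn$. Let $t\in[0,1]$. For $1\leq\ell\leq L$, let $\lambda_\ell$ be a positive measure on $[0,1]^2$ of mass $1-t$, with marginals $\mu_\ell$ and $\mu_{-\ell}$. The pairs $(t,\lambda)$ form a compact set.

Consider the scheme on $C^{\oplus m}$ with the same slots as $\cS_m$ and the following independent states. With probability $t$, a slot of type $\ell$ carries its edge. Otherwise its two coordinates are measured separately, with a pair of reliabilities drawn from $\lambda_\ell/(1-t)$. Let $f(t,\lambda)$ be the average of $\cF^\theta/\nu$. This function is continuous, and it is polynomial along segments. Below, $o(1)$ tends to zero as $m\to\infty$, uniformly in all parameters.

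We have $f(1,0)=\cF(C^{\oplus m})/\nu+o(1)$. At $t=0$, the copies are independent given the design, so $\cF^\theta$ is a sum over the copies. With probability $1-o(1)$, the ports of a given copy lie in distinct slots, and they are then measured through the field $\mu$. Hence
\begin{equation}\label{initial}
f(0,\lambda)=\psi(\mu)+o(1)=g(0,\mu)+o(1).
\end{equation}

Fix $\delta>0$. The function $f(t,\lambda)-g(t,\mu)+\delta t$ is lower semicontinuous, so it attains its minimum at some point $(t,\lambda)$. We show that $t=0$ when $m$ is large.

Suppose that $t>0$. Let $\alpha^\theta_\ell$ and $\alpha^\theta_{-\ell}$ be the laws associated with the scheme in which one slot of type $\ell$ is removed. This defines a field $\alpha^\theta$, whose average over $\theta$ we denote by $\alpha$. For a field $b$, set $\lambda^\eps_\ell=\lambda_\ell+\eps\,b_\ell\otimes b_{-\ell}$. The derivative of $f(t-\eps,\lambda^\eps)$ at $\eps=0$ is a sum over the slots. Each term is the effect of replacing the edge of that slot by two measurements, through $b_\ell$ and $b_{-\ell}$. There are $\nu\rho_\ell-q$ slots of type $\ell$, so Lemma \ref{increments} gives
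$$\frac d{d\eps}f(t-\eps,\lambda^\eps)\Big|_{\eps=0}=\la\alpha,b\ra-\frac1{2T}\sum_{\theta<T}\la\alpha^\theta,(\alpha^\theta)'\ra+o(1).$$

The magnetization of a coordinate in the removed slot is a martingale in $\theta$. Hence every moment $\alpha^\theta_j[k]$ is nondecreasing in $\theta$. By Chebyshev's sum inequality, the average of $\alpha^\theta_j[k]\,\alpha^\theta_{-j}[k]$ is at least $\alpha_j[k]\,\alpha_{-j}[k]$. Summing over $j$ and $k$, we find
\begin{equation}\label{super}
\frac d{d\eps}f(t-\eps,\lambda^\eps)\Big|_{\eps=0}\leq\la\alpha,b\ra-\tfrac12\la\alpha,\alpha'\ra+o(1).
\end{equation}

Let $a$ be the field given by Lemma \ref{persist} at $(t,\mu)$. The marginals of $\lambda^\eps$ are $\mu+\eps b$. So the minimality of $(t,\lambda)$, together with \eqref{super}, implies
$$0\leq\la\alpha-a,b\ra-\tfrac12\la\alpha,\alpha'\ra+\tfrac12\la a,a'\ra-\delta+o(1).$$
For $b=(\alpha'+a')/2$, the first three terms cancel, because $\la\alpha,a'\ra=\la a,\alpha'\ra$. This is a contradiction for large $m$.

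The minimum is thus attained at $t=0$, where it is $o(1)$ by \eqref{initial}. Evaluating at $t=1$ gives $f(1,0)\geq g(1,0)-\delta+o(1)$.
\end{proof}

\subsection{Proof of Theorems \ref{Main} and \ref{First}}

Apply Proposition \ref{doubling} to $C,C^{\oplus2},C^{\oplus4},\dots$. For every $r$,
$$\Big|\frac{\cF(C)}n-\frac{\cF(C^{\oplus2^r})}{2^rn}\Big|\leq O(1)\sum_{i\geq0}(2^in)^{-1/60}=O(n^{-1/60}),$$
with constants depending only on $L$. By Propositions \ref{upper} and \ref{lower}, the second term on the left tends to $g(1,0)$ as $r\to\infty$. With \eqref{reduce}, this proves the estimate on $\E H_\sigma$.

Write the $\sigma_\ell$ as products of at most $n/2$ independent transpositions in total, as in Lemma \ref{variance}. Changing one of them modifies at most three edges, and hence changes $nH_\sigma$ by at most $3\log2$. The bounded differences inequality \cite{BLM} bounds the deviation probability by $2\exp(-4nx^2/(3\log2)^2)\leq2e^{-nx^2/2}$.

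Theorem \ref{First} is the case $C=C_1\oplus C_2$ and $L=1$, where the two blocks are $P_1$ and $P_{-1}$, the first has channel $\omega$, and the second has channel $\delta_0$.\qed

\subsection{Proof of Propositions \ref{Limit} and \ref{Erasure}}

In Proposition \ref{Limit}, index the constituents by their length $n$. The functions $\psi_n$ converge uniformly to some $\psi_\infty$. The conclusions of Lemma \ref{basic} pass to the limit. Lemmas \ref{monotone} and \ref{persist} use nothing else, so they hold for the function $g_\infty$ built from $\psi_\infty$, $\cE_\infty$ and the limiting weights. A limit point of fixed points of $\cE_n$ is a fixed point of $\cE_\infty$, whence $\limsup_ng_n(1,0)\leq g_\infty(1,0)$.

Conversely, fix $n$ and repeat the proof of Proposition \ref{lower} with $g_\infty$ in place of $g$. Equation \eqref{initial} acquires an error of at most $\sup|\psi_n-\psi_\infty|$. Inequality \eqref{super}, written with the limiting weights, acquires an error $O(\Delta_n)$, where $\Delta_n$ is the largest difference between a weight $\rho_j$ and its limit. We may therefore take any $\delta$ larger than a constant multiple of $\Delta_n$. Combining the result with Proposition \ref{upper} gives
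$$g_n(1,0)\geq g_\infty(1,0)-\sup|\psi_n-\psi_\infty|-O(\Delta_n).$$
Thus $g_n(1,0)\to g_\infty(1,0)$, and Theorem \ref{Main} yields Proposition \ref{Limit}.

In the setting of Proposition \ref{Erasure}, every posterior law in the proof of Proposition \ref{upper} is uniform on an affine subspace. All magnetizations then lie in $\{0,\pm1\}$, so the field $a$ of that proof consists of erasure channels. Such fields form a compact set that is stable under $b\mapsto\cE(b')$, and \eqref{compact} holds within this set. Hence Proposition \ref{upper} remains true with the maximum restricted to erasure fixed points. By Proposition \ref{lower}, the restricted maximum equals $g(1,0)$.\qed

\end{document}
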